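\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{obs}[theorem]{Observation}
\DeclareMathOperator{\crn}{cr}
\DeclareMathOperator{\pcr}{pcr}
\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\tot}[1]{\langle #1\rangle}

\title{Crossing Number is Linear in the Pair Crossing Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{crossing number} $\crn(G)$ of a graph $G$ is the least number of crossing points in a drawing of $G$ in the plane, and the \emph{pair crossing number} $\pcr(G)$ is the least number of pairs of edges that cross. How far apart these numbers can be is a basic question of the area, going back to Mohar and to Pach and T\'oth. The best published bound is $\crn(G)=O(\pcr(G)^{3/2})$. In this paper, we prove that $\crn(G)=O(\pcr(G))$ for all graphs $G$, which is optimal up to the constant factor. The same holds on every fixed surface.
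\end{abstract}

\section{Introduction}

The study of crossing numbers began with Tur\'an's brick factory problem~\cite{Turan}. The \emph{crossing number} $\crn(G)$ of a graph $G$ is the least number of crossing points in a drawing of $G$ in the plane; see Section~\ref{sec:prelim}. Computing it is NP-hard~\cite{GJ} and APX-hard~\cite{Cabello}, and Hlin\v{e}n\'y and Khazaliya~\cite{HK} showed that NP-hardness persists on graphs of constant path-width.

Work on the subject, including~\cite{HK}, usually starts from the fact that two edges cross at most once in an optimal drawing. This suggests that one could equally well minimize the number of \emph{pairs} of edges that cross. The resulting parameter is the \emph{pair crossing number} $\pcr(G)$. Clearly $\pcr(G)\le\crn(G)$. However, the usual way of removing a double crossing may create new crossing pairs, so it gives no converse. The question of how the two parameters are related was raised by Mohar (see~\cite{KM}) and by Pach and T\'oth~\cite{PT}.

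A long line of research bounds $\crn(G)$ in terms of $k=\pcr(G)$. Pach and T\'oth~\cite{PT} proved $\crn(G)\le 2k^2$, and Valtr~\cite{Valtr} obtained $O(k^2/\log k)$. T\'oth~\cite{Toth} brought in separators of string graphs and reached $O(k^{7/4}\log^{3/2}k)$. This was improved to $O(k^{3/2}\log^2k)$ by Matou\v{s}ek~\cite{Mat}, to $O(k^{3/2}\log k)$ by Karl and T\'oth~\cite{KT}, and to $O(k^{3/2})$ by Sol\'e Pi~\cite{SP}. The last bound already uses the optimal separator theorem of Lee~\cite{Lee}.

Other results depend on the vertex degrees or concern special settings. Improving on Kolman and Matou\v{s}ek~\cite{KM}, Sol\'e Pi~\cite{SP} showed $\crn(G)=O\big((k+\sum_v\deg(v)^2)\log|V(G)|\big)$. The two parameters agree for complete and complete bipartite graphs~\cite{SS26} and in the annulus setting~\cite{GJRW}, and their local versions are polynomially related~\cite{FPS}. The odd crossing number, on the other hand, can be smaller than both~\cite{PSS}.

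In this paper, we determine the order of magnitude for all graphs.

\begin{theorem}[cf.~Theorem~\ref{thm:strings} and Corollary~\ref{cor:main}]\label{thm:main}
There is an absolute constant $C$ such that every graph $G$ satisfies
\[\pcr(G)\le\crn(G)\le C\cdot\pcr(G).\]
The same holds for drawings on any closed surface, with $C$ depending only on the surface.
\end{theorem}

Consequently, every lower bound on the crossing number holds for the pair crossing number up to a constant factor. On any class of graphs, the values of the two parameters are also equally hard to approximate, up to a constant factor.

Our proof is a random redrawing process. Its only deep ingredient is Lee's theorem, which we use to find small dense subgraphs in the manner of Frederickson~\cite{Fred} and of Fox and Pach~\cite{FP}. Redrawing curves alongside a curve they cross is a classical device~\cite{SS04}, and our use of random pivots resembles that of Ailon, Charikar and Newman~\cite{ACN}.

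Section~\ref{sec:prelim} collects the standard tools. Section~\ref{sec:main} contains the proof, divided into a preprocessing step (Section~\ref{sub:pre}), the moves (Sections~\ref{sub:moves} and~\ref{sub:bypass}), the process (Section~\ref{sub:process}) and its analysis (Sections~\ref{sub:claims} and~\ref{sub:correct}). Section~\ref{sec:concl} lists open problems.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and may have parallel edges.

\subsection{Drawings}

All curves are polygonal and in general position: apart from common ends, they meet in finitely many proper crossings, with two branches at each. In a \emph{drawing} of a graph, the vertices are distinct points and the edges are simple curves with no vertex in their interior. The minimum number of crossings in a drawing of $G$ is $\crn(G)$. The minimum number of pairs of edges that cross at least once is $\pcr(G)$.

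A \emph{string system} is a finite family of simple curves, called \emph{strings}, with pairwise distinct ends. A \emph{redrawing} replaces each string by a simple curve with the same ends, inside a prescribed, arbitrarily thin, neighborhood of the union of the strings. To \emph{erase the loops} of a curve, we walk along it and, at each self-crossing, continue from the later visit to that point.

\begin{obs}\label{obs:swap}
Any $r$ curves of a family can be redrawn so that they are simple, have at most $r^2$ crossings among themselves, and cross the other curves in no new point.
\end{obs}
\begin{proof}
Erase loops, and exchange the subarcs between two crossings of the same two curves, for as long as possible. Each step decreases the number of crossings among the $r$ curves.
\end{proof}

\begin{obs}\label{obs:route}
Let $T$ be a tree drawn without self-crossings, and let some curves cross $T$ at interior points of its edges. Any family of paths of $T$ can be drawn in a thin disc around $T$, with prescribed distinct ends on the boundary of the disc next to the ends of the paths, so that
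\begin{itemize}
\item two of them cross at most once, and only if the paths intersect in $T$; and
\item each crosses the other curves exactly once next to every crossing on its path, and nowhere else.
\end{itemize}
\end{obs}
\begin{proof}
The other curves meet the disc in pairwise disjoint short chords. Map the disc to a convex one in which these chords are straight, and draw the paths as straight chords.
\end{proof}

\subsection{String Graphs and Separators}

A \emph{string graph} is the intersection graph of a string system. The \emph{density} of a graph is the maximum of $|E(\Gamma')|/|V(\Gamma')|$ over its nonempty subgraphs $\Gamma'$.

\begin{theorem}[Lee~\cite{Lee}]\label{thm:lee}
For every $h$ there is a constant $c$ with the following property. Let $\Gamma$ be an intersection graph of connected subgraphs of a $K_h$-minor-free graph. Then $V(\Gamma)$ has a partition $V_0\cup V_1\cup V_2$ with $|V_0|\le c\sqrt{|E(\Gamma)|}$, with $|V_1|,|V_2|\le\frac23|V(\Gamma)|$, and with no edge between $V_1$ and $V_2$.
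\end{theorem}

This applies to string graphs in the plane ($h=5$) and on every fixed surface.

\begin{lemma}\label{lem:cluster}
Let $\Gamma$ be a string graph of density at most $\Delta$, where $\Delta\ge1$, and let $E'$ be a set of at least $x|V(\Gamma)|>0$ of its edges. Then there is a nonempty set $U$ of $O(\Delta)$ vertices, each of which is joined to $U$ by at least $x/2$ edges of $E'$.
\end{lemma}
\begin{proof}
Put $C_0=(12c)^2$ and start with the set $V(\Gamma)$. While some current set $W$ has more than $C_0\Delta$ vertices, apply Theorem~\ref{thm:lee} to $\Gamma[W]$ and replace $W$ by $V_0\cup V_1$ and $V_0\cup V_2$. Both new sets have size at most $\frac34|W|$, and their total size is at most $(1+c\sqrt{\Delta/|W|})\,|W|$. Along any branch of the recursion, these factors multiply to at most $\exp(\frac1{12}\sum_{j\ge0}(3/4)^{j/2})<2$. So the final sets have total size at most $2|V(\Gamma)|$, and every edge lies inside one of them. Hence some final set $W$ spans at least $x|W|/2$ edges of $E'$. Repeatedly delete from $W$ a vertex with fewer than $x/2$ such edges.
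\end{proof}

\begin{obs}\label{obs:paths}
Consider $p\ge4u^2$ three-vertex paths $(a,c,b)$ in a graph on $u$ vertices. At least half of them have the same ordered pair of ends as at least $p/(4u^2)$ of the others.
\end{obs}
\begin{proof}
Group the paths by their ends. The groups of size less than $p/(2u^2)$ contain at most half of the paths, and $p/(2u^2)\ge2$.
\end{proof}

\section{Redrawing Process}\label{sec:main}

In this section, we prove the following statement about strings.

\begin{theorem}\label{thm:strings}
Every string system with $k$ crossing pairs, in the plane or on a fixed surface, has a redrawing with $O(k)$ crossings.
\end{theorem}

\begin{corollary}\label{cor:main}
In the plane and on every fixed surface, $\crn(G)=O(\pcr(G))$.
\end{corollary}
\begin{proof}
Take a drawing with $\pcr(G)$ crossing pairs. Remove a short uncrossed piece at both ends of every crossed edge, apply Theorem~\ref{thm:strings} to the resulting strings, and put the pieces back. A thin neighborhood of the strings avoids the vertices and the uncrossed edges, and the new curves can be kept off the removed pieces.
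\end{proof}

The surface matters only through Theorem~\ref{thm:lee}, since all our changes are local. We assume that every string crosses another one.

\subsection{High-level Idea}

The basic move is a \emph{pivot} on a curve $e$: every curve entangled with $e$ is rerouted along $e$ from its first to its last crossing with $e$. A rerouted curve $f$ picks up some crossings of $e$. If pivots are chosen uniformly at random, this is offset by the equally likely event that $e$ is rerouted along $f$ and loses those crossings. The remaining cost consists of crossings among the rerouted curves. Each time the typical degree halves, it is roughly constant per entangled pair, so it adds up to about $k\log k$.

To remove the logarithm, we make the number of entangled pairs decrease geometrically. At time $t$ we work at the scale $d=1/t$, and a string becomes \emph{active} only when $d$ has come down to its own degree. Keeping a string active costs $O(d)$ per scale, which is a geometric series. So it suffices to keep the average degree of the active curves small compared with $d$. If it is not small, Lemma~\ref{lem:cluster} gives many four-cycles. Then many curves can be sent along the same three curves, which destroys order $d^2$ pairs at once. We call this a \emph{bypass}.

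Two further devices are needed. First, a preprocessing step ensures that strings which are not yet active interfere little. Second, a small fraction of the pivots \emph{freeze} the rerouted arcs. Freezing cuts curves into pieces of smaller degree and stops crossings from being copied forever. It can also multiply entangled pairs, but the other pivots destroy such pairs much faster.

\paragraph{Constants.}
Put $K=144$, $R=108$ and $A=10^8$. Further constants
\[Q_1,\quad M,\quad Q_2,\quad L,\quad 1/\nu,\quad \Lambda\]
are chosen in this order, each sufficiently large in terms of the earlier ones. Put $\eps=K/\Lambda$. Until Lemma~\ref{lem:end}, constants hidden in $O(\cdot)$ and $\Omega(\cdot)$ do not depend on $M$ or on the later constants.

\subsection{Preprocessing}\label{sub:pre}

A \emph{link} is a nonempty set of crossings between the same two curves $f$ and $g$. It is a link \emph{at} $f$, with \emph{partner} $g$, and vice versa. The \emph{hull} on $f$ of a set of crossings is the smallest subarc of $f$ that contains them.

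\begin{lemma}\label{lem:pre}
There are a redrawing, a partition of its crossings into at most $2k$ links, and powers of two $\delta(g)\ge1$ with $\sum_g\delta(g)\le8k$, such that every string $g$ has at most $\delta(g)$ links and the following holds. For every string $f$ and every power of two $\rho$, among the hulls on $f$ of the links whose partners have $\delta\le\rho$,
\begin{enumerate}[\rm(W1)]
\item at most $K\rho$ contain any given point, and
\item each meets at most $3K\rho$ others.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with one link for each crossing pair. At all times, let $\delta(g)$ be the least power of two that is at least the number of links $g$ has ever had. We proceed in stages $\rho=1,2,4,\dots$. In stage $\rho$, a hull is \emph{low} if its partner has $\delta\le\rho$, and \emph{top} if its partner has $\delta=\rho$. The stage continues while some string $f$ has
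\begin{enumerate}[(i)]
\item a low hull containing more than $K\rho$ low hulls, or
\item a point contained in more than $K\rho$ low hulls.
\end{enumerate}
In either case $\delta(f)>\rho$. When the stage ends, (W1) and (W2) hold for $\rho$.

A step selects an inclusion-maximal low hull $J$ on $f$, with partner $g$, as specified below. It replaces $J$ by an arc that runs beside $g$ between the ends of $J$. Each link of $g$ with a third string that this arc passes gives one new link at $f$. The arc crosses $g$ at most once, at its very end, and this crossing is a new link too. We then erase the loops of $f$. At most $\rho$ links are created.

By maximality, no low hull extends beyond $J$ on both sides. So the old low hulls on $f$ shrink and avoid the new arc. The low hulls on the new arc are shrunken copies of those on $g$, apart from one isolated point. The new hulls on other strings have partner $f$ and are not low. Hence (W1) and (W2) persist for all powers of two below $\rho$.

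Divide each string into \emph{segments} at the ends of the arcs inserted in this stage. Every low hull lies in one segment. Put $u=K\rho/8$, and let $\Phi$ be the sum of $\max(0,n-u)$ over all segments, where $n$ is the number of top hulls in the segment. A new arc contributes nothing to $\Phi$. We select $J$ so that the step destroys at least $u$ links or decreases $\Phi$ by at least $u$, before the values $\delta$ are updated.

In case (i), take a maximal low hull containing the given one. In case (ii), by (W1) for $\rho/2$, the point lies in a set $X$ of at least $4u$ top hulls. Let $J_1,\dots,J_s$ be the maximal low hulls through the point, in their order along $f$. If some $J_i$ contains at least $u$ members of $X$, take it. Otherwise, let $l_i$ count the members of $X$ that start before $J_i$. Then $l_1=0$ and $l_s>3u$. Also $l_{i+1}-l_i<u$, since the hulls counted by this difference lie in $J_i$. So $u\le l_i<2u$ for some $i$, and more than $u$ members of $X$ end after $J_i$. Replacing this $J_i$ decreases $\Phi$ by at least $u$.

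The initial value of $\Phi$, plus all its increases caused by updates of $\delta$, is at most $\rho$ times the number of strings that have $\delta=\rho$ at some moment of the stage. Let $n_0$ be the number of links that have ever existed, so $\sum_g\delta(g)\le4n_0$. Summing over the steps of all stages gives $\sum u\le n_0+2\sum_g\delta(g)\le9n_0$. Thus $n_0\le k+\sum\rho\le k+72n_0/K$, that is, $n_0\le2k$. In particular, the procedure terminates.
\end{proof}

\subsection{Configurations and Basic Moves}\label{sub:moves}

\subsubsection{Configurations.}
During the process, every string is represented by a chain of oriented curves joined end to end. A curve is \emph{live} or \emph{frozen}. The live curves form a string system, and each of them is \emph{active} or \emph{passive}. A passive curve represents a whole string and keeps its value $\delta$ from Lemma~\ref{lem:pre}. Each live curve consists of \emph{old arcs}, which are maximal subarcs unchanged since the preprocessing, and of \emph{runs}, which were inserted later.

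Some crossings between live curves are partitioned into links. All other crossings are \emph{loose}. Initially, all curves are passive and no crossing is loose. We maintain three invariants.
\begin{enumerate}[\rm({I}1)]
\item Two linked active curves have exactly one link, and it contains all their crossings.
\item On a live curve, loose crossings lie on runs. A link at a passive curve is a subset of an initial link and lies on old arcs of both its curves.
\item On every live curve, the links with passive partners satisfy (W1) and (W2).
\end{enumerate}

A link at an active curve $f$ is called \emph{active} or \emph{passive} according to its partner. A passive link at $f$ is divided into \emph{blocks}, one for each old arc of $f$ that it meets; these are the \emph{passive blocks}. Every other link is a single block. When a block is divided, one part keeps its identity and the others count as newly created.

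Every block has \emph{mass} $1$. A loose crossing has mass $1$, $\nu$ or $0$ if two, one or none of its curves are live, respectively. For a subarc $\sigma$ of an active curve, $\mu(\sigma)$ is the total mass of the blocks and loose crossings contained in $\sigma$.

At time $t>0$ we write $d=1/t$. Let $\deg g$ be the number of links at $g$. A passive curve $g$ has the \emph{weight}
\[\omega_g=\min\{1,\ t\,(\Lambda\delta(g)+\deg g)\},\]
and it is \emph{activated} as soon as $\omega_g=1$. Active curves have weight $1$. So a passive curve has $\delta(g)<d/\Lambda$ and $\deg g<d$, and none is left at time $t_0=1/\Lambda$.

Table~\ref{tab} defines the quantities we track. There, $\kappa(h)=D_h$ for an active curve $h$. For a passive curve $g$, we put $\kappa(g)=t\sum D_f$, with one term for each link between $g$ and an active curve $f$.

\begin{table}[ht]\centering\renewcommand{\arraystretch}{1.2}
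\begin{tabular}{|l|l|l|}\hline
Quantity & Sum of & Over\\\hline
$D_f$ & the weight of the partner & the links at $f$\\
$V_f$ & $\kappa$ of the partner & the links at $f$\\
$H_f$ & $\mu(J)$ & the hulls $J$ on $f$ of active links\\
$H'_f$ & the number of blocks contained in $J$ & the hulls $J$ on $f$ of active links\\
$\Pi_f$ & $\Lambda\delta(g)$, where $g$ is the partner & the passive blocks at $f$\\\hline
\end{tabular}
\caption{Quantities attached to an active curve $f$.}\label{tab}
\end{table}

We write $H,H',\Pi$ for the sums over all active curves, and
\[S=\sum_fD_f,\qquad Y=\sum_fD_f^2,\qquad T=\sum_fD_f^3.\]
Finally, $N$ is the number of active curves and $P$ is the number of links between them.

\begin{obs}\label{obs:basic}
We have $\sum_fV_f\le Y$. For every active curve $f$,
\begin{enumerate}[\rm a)]
\item each point of $f$ lies in at most $\eps d$ hulls of passive links, and
\item at most $D_f^2+H'_f+2\eps dD_f+\Pi_f$ pairs of blocks at $f$ have intersecting hulls on $f$.
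\end{enumerate}
\end{obs}
\begin{proof}
The first statement follows from $t\deg g\le\omega_g$ for passive $g$, and a) follows from (W1). In b), at most $D_f^2$ pairs consist of two active blocks. A passive hull that meets an active hull lies inside it or contains one of its ends, which gives at most $H'_f+2\eps dD_f$ pairs. Charge a pair of passive blocks to the one whose partner $g$ has the larger $\delta$. Both lie on the same old arc, where each link has at most one block. So by (W2) a block is charged at most $3K\delta(g)\le\Lambda\delta(g)$ times.
\end{proof}

\subsubsection{Pivots and cuts.}
Suppose we are given disjoint sets of crossings on a curve $g$. To \emph{shortcut} $g$, walk along it. Whenever a crossing $x$ of one of the sets is met, delete the subarc from $x$ to the last crossing $y$ of that set, with tiny margins, and continue from there. The gap will be filled by a run from $x$ to $y$. This removes all the given crossings and needs at most one run per set.

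There are three basic moves.
\begin{itemize}
\item \emph{Soft pivot} on an active curve $e$ that has a link. Shortcut every curve linked with $e$, with respect to its blocks with $e$. Draw the runs and $e$ itself along $e$ by Observation~\ref{obs:route}. From now on, all of $e$ counts as a run.
\item \emph{Hard pivot} on $e$. Do the same, but freeze the runs of the active partners of $e$. Each of these partners is thereby cut into two active curves.
\item \emph{Cut} of an active curve $f$ at a passive link. Freeze a tiny arc of $f$ just before the first crossing of the link.
\end{itemize}
In a pivot, the loose crossings of $e$ itself are regarded as unchanged. A new crossing is either a \emph{copy} of one of them, or a \emph{fresh} crossing between two of the curves drawn along $e$. By (I2), runs of passive curves receive no copies. By (I1), active curves receive no loops.

After every move, including the bypasses defined below, we \emph{clean up}. We erase the loops of the live curves. Each link is restricted to its surviving crossings and divided among the resulting pairs of curves, and empty links disappear. Curves of weight $1$ are activated. Finally, all crossings of any two linked active curves are \emph{absorbed} into one link; this is done at every activation as well. A new crossing counts as a created loose crossing only if it is still loose after the clean-up. The invariants persist, because links with a passive curve never gain crossings and their crossings keep their order along both curves.

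When a move cuts an active curve $f$ in two, a link is \emph{broken at} $f$ if it had crossings on both remaining parts of $f$. Every move cuts each curve at most once.

\begin{obs}\label{obs:cut}
Consider a move, without the subsequent activations.
\begin{enumerate}[\rm a)]
\item It creates at most two blocks for each break of an active link, at most $\eps d$ blocks for each run or cut on an active curve, and no other blocks.
\item For a cut curve $f$, let $D_f^-$ and $D_f^+$ be the sums of the weights of the partners of those links that had a crossing on its first and second part, respectively. Then $Y$ increases by at most
\[\sum_{f\text{ cut}}\Big((D_f^-)^2+(D_f^+)^2-D_f^2+6\sum_{\lambda\text{ broken at }f}\kappa(\text{partner of }\lambda)\Big).\]
\end{enumerate}
\end{obs}
\begin{proof}
a) An active link broken at one or both of its curves falls into at most two or four links, respectively. A run or cut divides at most one old arc in two, so Observation~\ref{obs:basic}a) applies. Erasing loops divides no old arc.

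b) For an active curve $h$, let $u_h$ be the number of its active links broken at their partners, plus, for each passive link at $h$, $t$ times the number of broken links of its partner. Then $u_h\le D_h$. If $h$ is not cut, its new value of $D$ is at most $D_h+u_h$. If it is cut, the new values are at most $D_h^-+u_h$ and $D_h^++u_h$. In both cases $u_h$ adds at most $6D_hu_h$ to the sum of squares. Finally, $\sum_hD_hu_h$ is the sum of $\kappa$ over all breaks.
\end{proof}

\subsection{Bypasses}\label{sub:bypass}

Bypasses are used only at times $t\le t_0$, so $d\ge\Lambda$ is large throughout this subsection. An active curve $f$ is \emph{tame} if
\[D_f\le Ad,\qquad V_f,\,H_f,\,\Pi_f\le A^2d^2,\qquad H'_f\le2^{-15}d^2.\]
For a loose crossing $z$ on a curve $f$, let $C_f(z)$ be the set of partners of the active links at $f$ whose hulls on $f$ contain $z$. This set is empty if $f$ is not active.

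The \emph{contact} of two crossing active curves is their link if they have one, and one arbitrarily fixed crossing otherwise. If $f$ crosses $g$ and $h$, the \emph{side} $\sigma_f(g,h)$ is the smallest subarc of $f$ containing its contacts with $g$ and $h$. A \emph{quadrilateral} is a sequence $(m,a,c,b)$ of distinct tame curves in which cyclically consecutive curves cross. It has four sides, one on each curve.

Three distinct tame curves are \emph{$Q$-regular} if, for every way of naming them $f,g,h$,
\begin{enumerate}[\rm(R1)]
\item if $f$ and $g$ are linked, the hull of their link on $f$ has mass at most $Qd$;
\item this hull contains at most $Q$ loose crossings with $h$; and
\item $\sum_z|C_f(z)|\le Qd$, where $z$ ranges over the loose crossings of $f$ with $g$.
\end{enumerate}
Since $H_f\le A^2d^2$, for a fixed tame curve $f$,
\begin{equation}\label{eq:markov}
\begin{gathered}
\text{at most $2A^2d/Q$ curves $g$ violate (R1) or (R3), and}\\
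\text{at most $A^2d^2/Q$ pairs $(g,h)$ violate (R2).}
\end{gathered}
\end{equation}

\subsubsection{The move.}
A \emph{bypass} is specified by a $Q$-regular triple $(a,c,b)$ and a set of $r\le2d$ curves $m$, its \emph{members}, such that every $(m,a,c,b)$ is a quadrilateral. Write $\sigma_m=\sigma_m(a,b)$, and let $\mu^*_m$ be the total mass of the other three sides. We shall replace $\sigma_m$ by a frozen curve following those three sides.

The curves $a,b,c$ may be entangled with each other, so we first divide their union into \emph{cells}. Take the hulls of the contacts among $a,b,c$, on both curves of each contact. The connected components of their union are the \emph{knots}; there are at most three. The rest of $a,b,c$ consists of at most nine arcs. These arcs and the knots are the cells. In each knot we fix a spanning tree, by deleting tiny intervals that contain no crossing. Different cells can cross only at loose crossings among $a,b,c$, which we call \emph{overpasses}. The move consists of the following steps.
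\begin{enumerate}[1.]
\item Delete $\sigma_m$ from every member $m$, cutting $m$ in two.
\item Shortcut every live curve other than $a,b,c$, with respect to the intersections of its blocks with the cells. Each run is assigned its path in the corresponding arc or tree.
\item Join the two parts of each member $m$ by a frozen \emph{detour} within its other three sides. Reroute the detours and the curves $a,b,c$ along the tree of every knot they visit, so that each consists of $O(1)$ paths in cells.
\item Draw all these paths, cell by cell, by Observation~\ref{obs:route}, and apply Observation~\ref{obs:swap} to the detours.
\end{enumerate}
Afterwards $a,b,c$ have no links, and they count as runs. Let $s_m$ be the number of active links broken at $m$.

\begin{lemma}\label{lem:bypass}
There is a constant $c_Q\ge1$, depending only on $Q$, such that the following holds for a bypass in which $a,b,c$ have $n$ blocks in total.
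\begin{enumerate}[\rm a)]
\item The loose crossings created have total mass at most $c_Qd^2+O(n)+O(\nu)\sum_m\mu_m^*$. At most $(c_Qd^2+O(\sum_m\mu_m^*))/\nu$ of them have mass $0$.
\item $Y$ increases by $O(d^3)$.
\item At most $2\sum_ms_m+O(\eps d^2)$ blocks are created. The sum of $\delta(g)$ over the new runs on passive curves $g$ is $O(\eps d^2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Every block gives $O(1)$ runs. So b) and c) follow from tameness and Observation~\ref{obs:cut}.

For a), let $O_Q$ hide constants depending on $Q$. By (R1), the knots carry mass $O_Q(d)$. By (R1), tameness and Observation~\ref{obs:basic}a), they meet $O_Q(d)$ blocks, and so they contain $O_Q(d)$ runs. A run in an arc cell stays within the hull of its block.

First consider crossings that involve no detour.
\begin{itemize}
\item Paths in the same cell cross $O_Q(d^2)+O(n)$ times, by Observation~\ref{obs:basic}b).
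\item New crossings next to loose crossings of $a,b,c$ with other curves have mass at most $H_a+H_b+H_c$ in the arcs and $O_Q(d^2)$ in the knots.
\item An overpass $z$ between arc cells on $f$ and $g$ gives at most
\[(1+|C_f(z)|)(1+|C_g(z)|)-1\le(1+Ad)(|C_f(z)|+|C_g(z)|)\]
new crossings. By (R3), this sums to $O_Q(d^2)$.
\item By (R2), at most $6Q$ overpasses involve a knot. Each gives $O_Q(d^2)$ crossings.
\end{itemize}

Now consider the detour of $m$, before Observation~\ref{obs:swap} is applied. Its three sides meet the hulls of at most $\mu_m^*+O(d)$ blocks. So it crosses $O(\mu_m^*)+O_Q(d)$ live paths in its own cells. By (R2) and (R3), the same bound holds for its crossings with live paths at overpasses. The other loose crossings that it passes have mass $O(\mu^*_m)+O_Q(d)$. Thus the detour has $O(\mu^*_m)+O_Q(d)$ crossings with live curves, each of mass $\nu$. The bound for its crossings with older frozen curves is $1/\nu$ times larger. There are at most $2d$ detours, and in the end they cross each other at most $4d^2$ times.
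\end{proof}

\subsubsection{Existence of useful bypasses.}
A bypass is \emph{useful} if it has one of the three types in Table~\ref{tab:types}.

\begin{table}[ht]\centering\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|l|l|l|}\hline
Type & $Q$ & Members & Every member $m$ satisfies\\\hline
light & $Q_1$ & $r\ge d/(Q_1M)$ & $\sigma_m$ contains at least $d/32$ blocks, and $\mu_m^*\le3Ld$\\
dense & $Q_1$ & $r\ge d$ & $\mu(\sigma_m)\ge Md/8$ and $\mu_m^*\le3\mu(\sigma_m)$\\
heavy & $Q_2$ & $r\ge d/Q_2$ & $\mu(\sigma_m)\ge Ld$ and $\mu_m^*\le3\mu(\sigma_m)$\\\hline
\end{tabular}
\caption{Useful bypasses.}\label{tab:types}
\end{table}

\begin{claim}\label{cl:select}
For every $\beta>0$ there is $Q$ with the following property. Suppose that a set $U$ of $u\ge d/16$ tame curves contains at least $\beta u^4$ quadrilaterals with a side of mass at least $x$. Then there are a $Q$-regular triple $(a,c,b)$ and at least $\beta u/8$ quadrilaterals $(m,a,c,b)$ with $\mu(\sigma_m)\ge x$ and $\mu^*_m\le3\mu(\sigma_m)$.
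\end{claim}
\begin{proof}
By \eqref{eq:markov}, only $O(u^4/Q)$ quadrilaterals in $U$ contain three curves that are not $Q$-regular. For large $Q$, at least $\beta u^4/2$ of the given ones remain. Rotate each so that a side of maximum mass lies on its first curve. This gives at least $\beta u^4/8$ distinct quadrilaterals, and at least $\beta u/8$ of them agree in the last three curves.
\end{proof}

\begin{lemma}\label{lem:sparse}
If $t\le t_0$ and there is no useful bypass, then
\[dP\le\frac{d^2N}{8}+\frac{2Y+H+\Pi}{A}+2^{15}AH'.\]
\end{lemma}
\begin{proof}
An active curve $f$ has at most $D_f$ active links. If it is not tame, then
\[dD_f\le(D_f^2+V_f+H_f+\Pi_f)/A+2^{15}AH'_f.\]
As $\sum_fV_f\le Y$, it suffices to find a useful bypass when there are more than $dN/8$ links between tame curves. Surplus members can be discarded, so we ignore the condition $r\le2d$. Let $\Gamma$ be the intersection graph of the tame curves, and let $\Delta$ be its density. The hidden constants in this proof do not depend on $Q_1$.

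\smallskip\emph{Case 1: $\Delta\ge Md$.}
Apply Lemma~\ref{lem:cluster} to a densest subgraph of $\Gamma$. We get a set $U$ of $u=\Theta(\Delta)$ curves, each crossing at least $\Delta/2$ curves of $U$. Every $m\in U$ has $n\ge\Delta/2-Ad\ge\Delta/4$ loose contacts in $U$. If $a$ belongs to one of the first $\lfloor n/4\rfloor$ of them along $m$, and $b$ to one of the last $\lfloor n/4\rfloor$, then $\mu(\sigma_m(a,b))\ge n/2\ge Md/8$. There are $\Omega(u^3)$ such paths $(a,m,b)$. By Observation~\ref{obs:paths}, they give $\Omega(u^4)$ quadrilaterals with a side of mass at least $Md/8$. Since $Q_1$ and $M$ are large, Claim~\ref{cl:select} yields a dense bypass.

\smallskip\emph{Case 2: $\Delta<Md$.}
Apply Lemma~\ref{lem:cluster} to $\Gamma$, with $E'$ the set of linked pairs. We get a set $U$ of $u=O(Md)$ curves, each linked with at least $d/16$ curves of $U$.

Call a path $(a,c,b)$ of linked curves in $U$ \emph{rich} if $\sigma_c(a,b)$ contains at least $d/32$ blocks. Let $c\in U$ have $n$ links in $U$. Suppose that the hull of its link with $a$ is among the $\lfloor n/4\rfloor$ that start first, and the hull of its link with $b\neq a$ is among the $\lfloor n/4\rfloor$ that end last. Then $\sigma_c(a,b)$ contains at least $n/2$ of these hulls. So there are $\Omega(ud^2)$ rich paths.

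Two given tame curves lie together in $O(d)$ three-vertex paths of linked curves. By \eqref{eq:markov}, only $O(ud^2/Q_1)$ of the rich paths fail to be $Q_1$-regular. So $\Omega(ud^2)$ paths are \emph{good}, that is, rich and $Q_1$-regular. By Observation~\ref{obs:paths}, at least half of the good paths $(a,c,b)$ share their ends with $\Omega(d^2/u)=\Omega(d/M)$ other good paths $(a,m,b)$.

Suppose that, for one of these paths $(a,c,b)$, at least half of the resulting quadrilaterals $(m,a,c,b)$ have all sides of mass at most $Ld$. Then they form a light bypass. Otherwise, there are $\Omega(d^4)=\Omega(u^4/M^4)$ quadrilaterals in $U$ with a side of mass at least $Ld$. Since $Q_2$ is large in terms of $M$, Claim~\ref{cl:select} yields a heavy bypass.
\end{proof}

\subsection{The Full Process}\label{sub:process}

We start at time $0$ from the output of Lemma~\ref{lem:pre}. Moves are triggered by independent Poisson clocks:
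\begin{itemize}
\item every active curve with a link is the subject of a soft pivot at rate $R$, and of a hard pivot at rate $1$;
\item every active curve is cut at each of its passive links at rate $\omega_g$, where $g$ is the partner.
\end{itemize}
In addition, while $t\le t_0$, we perform a useful bypass whenever one exists, chosen by a fixed rule. For a fixed configuration, usefulness is a closed condition on $t$, so this is well defined. The process ends when no link is left.

Let $\tau$ be a stopping time by which only a bounded number of moves have been made, and consider the process up to $\tau$. For a quantity $F$ that changes with time, write $\tot F$ for the expectation of its integral over $[0,\tau]$. We use throughout that the expected total effect of the clocks equals the expected integral of its rate. We also define four expected totals, all of which are finite:
\begin{itemize}
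\item $B$, the number of blocks ever created, including the initial ones;
\item $Z$, the mass of all blocks and loose crossings ever created, so $B\le Z$;
\item $E$, the sum of $c_Qd^2$ over all bypasses, with $Q$ as in Table~\ref{tab:types};
\item $I$, the integral of $d\cdot S$ over $[0,\min(\tau,t_0)]$.
\end{itemize}

\subsection{Counting Claims}\label{sub:claims}

\begin{claim}\label{cl:easy}
We have $\tot H\le Z$, $\ \tot{H'}\le B/50$, $\ \tot\Pi\le B$, and $E=O(MB+Z/M)$.
\end{claim}
\begin{proof}
Let $e$ and $f$ be linked active curves. Every block and loose crossing in the hull of their link on $f$ is destroyed by a pivot on $e$, which has rate $R+1$. A pair consisting of such an object and the curve $e$ is counted at most twice in $H$ and in $H'$. So $\tot H\le2Z/(R+1)$ and $\tot{H'}\le2B/(R+1)$. A block with partner $g$ is passive for time at most $1/(\Lambda\delta(g))$, which gives $\tot\Pi\le B$.

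A bypass destroys everything contained in the sides $\sigma_m$, and each object lies in at most two of them. So a light bypass destroys $\Omega(d^2/M)$ blocks, a dense one destroys mass at least $Md^2/16$, and a heavy one destroys mass at least $Ld^2/(2Q_2)\ge Mc_{Q_2}d^2$.
\end{proof}

\begin{claim}\label{cl:blocks}
$B=O\big(k+\eps(I+E)+Z/M^2\big)$.
\end{claim}
\begin{proof}
There are at most $2k$ initial blocks. We count the others by their origin.

\emph{Pivots and cuts.} A hard pivot breaks an active link $\lambda$ at $f$ only if the hull removed from $f$ lies inside the hull of $\lambda$. A cut at a passive link breaks $\lambda$ only if the passive hull lies inside the hull of $\lambda$ or contains its last point. So active links are broken at total rate at most $H'+\eps dS$, and the second term occurs only before $t_0$. Runs and cuts on active curves occur at total rate at most $(R+1)S$. By Observation~\ref{obs:cut}a), at most $2\tot{H'}+O(\eps I)\le B/25+O(\eps I)$ blocks are created.

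\emph{Activations.} When $g$ is activated, it has at most $\delta(g)$ links with passive curves. So at most $\delta(g)$ blocks are created for each run on $g$. The runs placed by pivots account for at most $(R+1)\tot\Pi/\Lambda\le\eps B$ blocks. Those placed by bypasses account for $O(\eps E)$, by Lemma~\ref{lem:bypass}c).

\emph{Bypasses.} These create $O(\eps E)$ blocks, plus $2s_m$ for each member. The hull of a link broken at $m$ contains $\sigma_m$. In a light bypass, this gives $s_m\le32H'_m/d\le d/1024$. So $2s_m$ is at most $1/16$ of the number of blocks in $\sigma_m$, and these terms add up to at most $B/8$. In the other two types,
\[s_m\le H_m/\mu(\sigma_m)=O\big(\mu(\sigma_m)/M^2\big),\]
and these terms add up to $O(Z/M^2)$.

Since $1/25+\eps+1/8<1/2$, the claim follows.
\end{proof}

\begin{claim}\label{cl:mass}
$Z\le10^5(\tot Y+I)+O(B+E)$. Moreover, the expected number of loose crossings ever created is $O(L/\nu)\cdot(Z+E+I+\tot Y)$.
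\end{claim}
\begin{proof}
Let $X=Z-B$ be the mass of the loose crossings created, and let $F$ be the part of $X$ that does not come from copies made in pivots.

In a pivot on $e$, the number of fresh crossings is at most the number of blocks at $e$, all of which are destroyed, plus the number of pairs in Observation~\ref{obs:basic}b). So the expected number of fresh crossings is at most $(R+1)(\tot Y+I)+O(B)$. The expected sum of $\mu_m^*$ over all members of all bypasses is $O(LB+Z)=O(LZ)$. With Lemma~\ref{lem:bypass}a) we get
\begin{equation}\label{eq:F}
F\le(R+1)(\tot Y+I)+O(B+E)+O(\nu LZ).
\end{equation}

Now consider a loose crossing $z$ between curves $e$ and $g$, and put $n_z=|C_e(z)\cup C_g(z)|$. Pivots destroy $z$ at rate at least $(R+1)n_z$. A pivot on $e$ can copy $z$ only to curves in $C_e(z)$, and a pivot on $g$ only to curves in $C_g(z)$.

Suppose that $f$ lies in both sets. Then $e$ and $g$ are active, and they are not linked, by (I1). The hulls on $f$ of its links with $e$ and $g$ are distinct. By symmetry, assume that the hull for $g$ is not contained in the hull for $e$. A soft pivot on $e$ does not move $g$, so the link between $f$ and $g$ survives it. Therefore the copy of $z$ on $f$, if there is one, is absorbed.

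It follows that soft pivots create loose copies of $z$ at rate at most $Rn_z$, each of the same mass as $z$. Hard pivots create copies at rate at most $2n_z$, each of at most $\nu$ times that mass. Since no more mass is destroyed than is created,
\[X\le F+\frac{R+2\nu}{R+1}\,X,\qquad\text{and hence}\qquad X\le2(R+1)F.\]
As $\nu L$ is small and $4(R+1)^2<10^5$, the first statement follows from \eqref{eq:F}.

At most $Z/\nu$ loose crossings of positive mass are created. Only these are copied in pivots, and by the rates above they have at most $Z/\nu$ copies of mass $0$. The other crossings of mass $0$ are fresh or are counted in Lemma~\ref{lem:bypass}a).
\end{proof}

The next claim controls the degrees. This is where we need soft pivots to be much more frequent than hard ones.

\begin{claim}\label{cl:drift}
Apart from activations and bypasses, the expected rate of change of $Y$ is at most $-T/4+3dY$. After time $t_0$, it is at most $-T/4$.
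\end{claim}
\begin{proof}
Fix an active curve $f$. For a link $\lambda$ at $f$, let $w_\lambda$ be the weight of its partner. Each link $\lambda$ causes $f$ to be cut at rate $w_\lambda$: by a hard pivot on its partner if $\lambda$ is active, and by a cut at $\lambda$ otherwise. Compare the hulls on $f$ of all links with the hull of $\lambda$, and let
\[l_\lambda,\qquad r_\lambda,\qquad i_\lambda,\qquad p_\lambda,\qquad q_\lambda\]
be the total weights of the links whose hulls start before it, end after it, lie inside it, start in it, and end in it, respectively. All five are at most $D_f$. By Observation~\ref{obs:basic}a),
\begin{equation}\label{eq:pq}
\sum_{\lambda\text{ passive}}p_\lambda\le\eps dD_f,\qquad\sum_{\lambda\text{ passive}}q_\lambda\le\eps dD_f.
\end{equation}

\emph{Soft pivots.} They increase no value of $D$. A soft pivot on the partner of an active link $\lambda$ decreases $D_f$ by at least $i_\lambda$. So soft pivots contribute at most
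\begin{equation}\label{eq:soft}
-R\sum_f\sum_{\lambda\text{ active}}D_f\,i_\lambda.
\end{equation}

For hard pivots and cuts we use Observation~\ref{obs:cut}b), and treat its two kinds of terms in turn.

\emph{The two parts of $f$.} When $\lambda$ causes a cut, $D_f^-\le l_\lambda$. Moreover, $D_f^+\le r_\lambda$ if $\lambda$ is active, and $D_f^+\le r_\lambda+q_\lambda\le D_f$ if it is passive. Both $\sum_\lambda w_\lambda l_\lambda^2$ and $\sum_\lambda w_\lambda r_\lambda^2$ are lower Riemann sums of $x^2$ over $[0,D_f]$, so each is at most $D_f^3/3$. By \eqref{eq:pq}, the terms $(D_f^-)^2+(D_f^+)^2-D_f^2$ contribute in total at most $-T/3+2\eps dY$.

\emph{Broken links.} We use the inequality $6xy\le x^2/12+108y^2$. As in Claim~\ref{cl:blocks}, an active link $\lambda$ with partner $h$ is broken at $f$ at rate at most $i_\lambda+\eps d$. It contributes at most
\[6D_h(i_\lambda+\eps d)\le D_h^2/12+108D_f\,i_\lambda+6\eps dD_h.\]
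Since $R=108$, the middle terms are cancelled by \eqref{eq:soft}.

A passive link $\lambda$ is broken at rate at most $p_\lambda$. Fix a passive curve $g$, let $\lambda$ range over its links with active curves, and call these curves $f(\lambda)$. Since $t\deg g\le\omega_g$, these links contribute at most
\[6t\Big(\sum_\lambda D_{f(\lambda)}\Big)\Big(\sum_\lambda p_\lambda\Big)\le\omega_g\sum_\lambda\big(D_{f(\lambda)}^2/12+108p_\lambda^2\big).\]
The terms with denominator $12$ in the last two displays add up to $T/12$. By \eqref{eq:pq}, the remaining uncancelled terms add up to at most $114\eps dY$.

\emph{Passage of time.} Between moves, the weights of passive curves are proportional to $t$. This contributes at most $2dY$.

The sum is at most $-T/4+(2+116\eps)dY$. All multiples of $dY$ come from passive curves, so they vanish after $t_0$.
\end{proof}

\begin{corollary}\label{cor:Y}
If $\tau\le t_0$, then $\EE[\tau\,Y(\tau)]+\tot Y\le25I+O(B+E)$.
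\end{corollary}
\begin{proof}
For $x\ge0$ we have $5x^2\le tx^3/4+25dx$. So, apart from activations and bypasses, the expected rate of change of $tY$ is at most $4Y-tT/4\le-Y+25dS$.

A bypass increases $tY$ by $O(d^2)$. A move at most doubles the degree of a passive curve $g$, so $\deg g\le2d$ when $g$ is activated. The activation thus increases $tY$ by at most $t(\deg g)^2\le2\deg g$. These terms add up to at most $4B$.
\end{proof}

\begin{claim}\label{cl:I}
If $\tau\le t_0$, then $I\le I/4+(4\tot Y+2Z)/A+O(\Lambda k+B+E)$.
\end{claim}
\begin{proof}
We have $d(S-2P)\le\sum_g(\Lambda\delta(g)+\deg g)\deg g$, where $g$ ranges over the passive curves. Let $n_g$ be the largest degree of $g$ while it is passive. During that period $t\le1/(\Lambda\delta(g))$ and $\deg g\le\min(n_g,1/t)$. So the term of $g$ has integral at most $3n_g$, and $I\le2\tot{dP}+6B$.

An increase of $N$ by one at time $t$ adds at most $1/t=d$ to the integral of $d^2N$. At the activation of $g$ we have $d\le\Lambda\delta(g)+\deg g$. Hard pivots and cuts increase $N$ at total rate $S$, and a bypass increases it by at most $2d$. Hence
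\[\tot{d^2N}\le8\Lambda k+2B+I+2E.\]
At all but finitely many times there is no useful bypass. So the claim follows from Lemma~\ref{lem:sparse} and Claim~\ref{cl:easy}.
\end{proof}

\subsection{Correctness}\label{sub:correct}

We now combine the estimates, first up to time $t_0$ and then for the whole process.

\begin{lemma}\label{lem:first}
If $\tau\le t_0$, then $B$, $Z$, $E$, $I$, $\tot Y$ and $\EE[\tau\,Y(\tau)]$ are all $O(\Lambda k)$.
\end{lemma}
\begin{proof}
Corollary~\ref{cor:Y} and Claim~\ref{cl:mass} give $\tot Y\le25I+O(B+E)$ and $Z\le26\cdot10^5I+O(B+E)$. Substitute these into Claim~\ref{cl:I}. Since $A=10^8$, the coefficient of $I$ on the right is less than $1/2$. Together with Claim~\ref{cl:easy}, this yields
\[I+Z=O(\Lambda k+B+E)=O(\Lambda k+MB+Z/M).\]
Since $\eps\le M^{-3}$ and $E=O(MZ)$, Claim~\ref{cl:blocks} gives
\[B=O\big(k+(I+Z)/M^2\big).\]
Therefore $I+Z=O\big(\Lambda k+(I+Z)/M\big)$. The hidden constant does not depend on $M$, and $I+Z$ is finite. So for large $M$ we get $I+Z=O(\Lambda k)$. The other bounds follow from the two displays, Claim~\ref{cl:easy} and Corollary~\ref{cor:Y}.
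\end{proof}

From now on, hidden constants may depend on all the constants we have fixed.

\begin{lemma}\label{lem:end}
The process ends almost surely, and it creates $O(k)$ loose crossings in expectation.
\end{lemma}
\begin{proof}
Let $\tau$ be the time of the $n$-th move, or the end of the process if that comes first. Apply Lemma~\ref{lem:first} to $\min(\tau,t_0)$. It shows that $I$, $E$ and the part of $\tot Y$ before $t_0$ are $O(k)$. So is the expectation of $Y(t_0)$, counted as zero when $\tau<t_0$.

After $t_0$ there are no activations or bypasses. All values $D_f$ are then integers, so $T\ge Y$. By Claim~\ref{cl:drift}, the part of $\tot Y$ after $t_0$ is at most four times the expectation of $Y(t_0)$. Hence $\tot Y=O(k)$.

Claims~\ref{cl:blocks} and~\ref{cl:mass} hold for $\tau$ itself. Since $M$ is large, together they give $B,Z=O(k)$. The second part of Claim~\ref{cl:mass} then bounds the expected number of loose crossings by $O(k)$.

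Every pivot destroys a block, cuts occur at rate at most $S\le dS$ and only before $t_0$, and every bypass contributes at least $1$ to $E$. So the expected number of moves is at most $B+I+E=O(k)$. None of these bounds depends on $n$, and the lemma follows by monotone convergence.
\end{proof}

When the process ends, there are no links, so every crossing is loose. By Lemma~\ref{lem:end}, some outcome has $O(k)$ crossings. It arises by finitely many moves, each of which can be made in an arbitrarily thin neighborhood of the previous curves. Concatenating the chain of each string and erasing loops gives the required redrawing. This proves Theorem~\ref{thm:strings}, and with it Theorem~\ref{thm:main}.

\section{Conclusion}\label{sec:concl}

We have shown that counting crossing points and counting crossing pairs give the same graph parameter up to an absolute constant factor, with no assumption on the degrees or the structure of the graph.

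Our constant is very large, and the proof says nothing about its optimal value. On surfaces, the constant depends on the genus through Theorem~\ref{thm:lee}, and it would be interesting to know whether this dependence is necessary. We have also not bounded the number of crossings inside links during the process. It is natural to ask whether a drawing with $O(k)$ crossings can be computed in polynomial time from a drawing with $k$ crossing pairs.

\end{document}
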